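\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{condD}{Condition D}
\newtheorem*{condMone}{Condition M.1}
\newtheorem*{condMtwo}{Condition M.2}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1: #2.}\enspace}

\title[Poisson Laws for Single Orbits]{Poisson Laws for Single Orbits
and the Thin Annuli Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
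We determine the spacing statistics of a single typical orbit of a $C^2$
diffeomorphism, for every ergodic hyperbolic measure of positive entropy
that is an SRB measure or an equilibrium state of a H\"older potential.
No mixing assumption is made. If the measure has a density, then along
almost every orbit the number of close neighbours of an orbit point has a
limiting empirical law, which is a mixture of Poisson laws. If the radii
are adjusted to give all balls the same mass, the limit is Poisson, and
the measure may be singular. The proof freezes the centres of the balls
and so reduces the problem to the Poisson law for visits to a fixed ball,
which we prove in the same generality. The main obstacle is the mass near
the boundary of a ball. We show that every ergodic measure of positive
entropy has thin annuli at almost every point, along all radii and in
every dimension.
\end{abstract}

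\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Birkhoff's theorem describes a typical orbit of an ergodic system
$(X,T,\mu)$ on the macroscopic scale. If
\[
  Z_N(x,B)=\sum_{j=0}^{N-1}\one_B(T^jx),
\]
then $Z_N(x,B)/N\to\mu(B)$ for $\mu$-a.e.\ $x$. The theorem says nothing
about balls of measure comparable to $1/N$, where individual points of the
orbit become visible. On that scale an independent sample obeys Poisson
statistics. Does a single chaotic orbit do the same?

The question is usually posed in terms of \emph{spacings}. Given radius
functions $r_N\colon X\to(0,\infty)$, let
\begin{equation}\label{eq:spacing}
  \mathcal N_N(x,k)=\frac1N\#\bigl\{0\le i<N:
  Z_N\bigl(x,B(T^ix,r_N(T^ix))\bigr)=k+1\bigr\}.
\end{equation}
This is the proportion of orbit points with exactly $k$ close neighbours.
One orbit supplies both the targets and the points that visit them, and
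there is no average over $x$. In the classical \emph{hitting problem} the
ball is fixed and $x$ is random.

We solve both problems for the standard measures of smooth ergodic theory.
Let $T$ be a $C^2$ diffeomorphism of a closed Riemannian manifold $X$.
We call an invariant probability measure \emph{admissible} if it is
ergodic, has positive entropy and no zero Lyapunov exponent, and is either
an SRB measure or an equilibrium state of a H\"older potential (on $X$, or
on a hyperbolic basic set). Informally, the results are as follows.
\begin{enumerate}[label=\Roman*.]
\item \textbf{Averaged Poisson law for spacings.}
  If $\mu$ is admissible and absolutely continuous, and
  $r_N=sN^{-1/\dim X}$, then \eqref{eq:spacing} converges almost surely to
  a mixture of Poisson laws determined by the density.
\item \textbf{Poisson law for spacings.}
  If $\mu$ is any admissible measure and the balls have mass $t/N$, then
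  \eqref{eq:spacing} converges almost surely to $e^{-t}t^k/k!$.
\item \textbf{Poisson law for hitting.}
  For every admissible measure, the number of visits to $B(y,r)$ is
  asymptotically Poisson as $r\to0$, for almost every $y$.
\item \textbf{Thin annuli.}
  For every ergodic measure of positive entropy, a polynomially thin
  neighbourhood of $\partial B(y,r)$ has negligible mass compared with
  $B(y,r)$, for almost every $y$.
\end{enumerate}
Results I and II rest on Result III, which for singular measures rests on
Result IV. We assume no rate of mixing, no tail estimate and no lower
bound on the dimension. The system need not be mixing.

\subsection{Spacing statistics}
For $Tx=bx \pmod 1$ with $b\ge2$ an integer, Poisson spacings of almost
every orbit follow from the theorem of Rudnick and Zaharescu \cite{RZ} on
lacunary sequences. Its proof is arithmetic. For nonlinear systems, Baker
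and Todd \cite{BT} recently showed under mixing assumptions that the
\emph{pair correlation} of almost every orbit behaves like that of an
independent sample. The pair correlation does not determine the law of the
spacings.

There is a symbolic counterpart. Peres and Weiss proved that almost every
digit sequence is \emph{Poisson generic}: the number of occurrences of a
random word in an initial segment of suitable length is asymptotically
Poisson (see \cite{ABM}). This was extended to exponentially $\psi$-mixing
processes in \cite{ABCMPW}. There the targets are cylinders, chosen
independently of the orbit. To our knowledge, the limit of
\eqref{eq:spacing} had not been determined even for nonlinear Anosov
diffeomorphisms.

Our starting point is the method of Rodriguez Sponheimer \cite{RS}, who
studies returns of $x$ to balls centred at $x$ itself. Building on Conze
and Le~Borgne \cite{CLB}, he freezes the centre on a small cell, discards
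a logarithmic stretch of time, and uses decorrelation to make the centre
independent of the remaining orbit \cite[Lemma~7.1]{RS}. A law for
self-centred targets thereby becomes an average of hitting laws. He finds
a mixture of Gaussian laws, which turns into a pure one when the radii are
adapted to the measure. Holland and Todd \cite{HT} had found a mixture of
Poisson laws for recurrence in interval maps.

We apply this freezing to each centre $T^ix$ in \eqref{eq:spacing}, in
both directions of time. That identifies the mean. To pass to almost every
orbit we use bounded differences, as Peres and Weiss do, together with
Stone's cone argument \cite{St}.

\subsection{The Poisson law for hitting}
The first Poisson laws for hyperbolic systems are due to Pitskel \cite{Pi}
and Hirata \cite{Hi}, and were obtained through symbolic dynamics.
Dolgopyat \cite{Do} treated balls for a class of rapidly mixing partially
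hyperbolic systems. For SRB measures modelled by Young towers, Chazottes
and Collet \cite{CC} assume exponential tails and one-dimensional unstable
manifolds. Polynomial tails are treated in \cite{HW,PS,SB}, under further
geometric hypotheses. For interval maps, inducing makes rates of mixing
unnecessary \cite{BSTV,BrT}. We know of no earlier theorem covering all
hyperbolic SRB measures, or all hyperbolic equilibrium states.

We also induce, using the codings of Sarig \cite{Sa13} and Ben Ovadia
\cite{BO}. Freezing enters a second time, to show that typical orbits
recur slowly. Short returns are then excluded by a density point argument
due to Saussol \cite{Sau}.

\subsection{Thin annuli}
To apply mixing to a ball, one approximates it by cylinders or by
Lipschitz functions. The error is the mass of an annulus, and for a
singular measure there is no evident reason for it to be small. A bound on
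it is therefore a common hypothesis; see \cite{HW,PS,RS,Sau}. Pawelec,
Urba\'nski and Zdunik \cite{PUZ} proved such a bound for arbitrary
measures along a large set of radii, and along all radii for conformal
iterated function systems. Result IV gives all radii without
conformality.

The proof finds a field of subspaces along which $\mu$ is spread out, and
shows that $\mu$ gives little mass to neighbourhoods of hypersurfaces
transverse to this field. That estimate is a directional relative of the
decay conditions in \cite{KLW,DFSU}. A sphere need not be transverse to
the field. We therefore intersect two spheres with random centres and use
the Cauchy--Schwarz inequality, as is common in incidence geometry.

\subsection{Applications and examples}
\begin{example}[Conservative diffeomorphisms]
Let $T$ be $C^2$ and preserve volume. By Pesin \cite{Pe}, the set where
all exponents are non-zero splits, modulo a null set, into ergodic
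components of positive volume. Normalised volume on each component is
admissible and has constant density there. Hence almost every orbit with
non-zero exponents has Poisson spacings.
\end{example}

\begin{example}[Singular measures]
Results II and III hold for every equilibrium state of a H\"older
potential on an infinite basic set of a $C^2$ Axiom~A diffeomorphism. They
also hold for every ergodic measure of maximal entropy of a $C^2$ surface
diffeomorphism with positive topological entropy.
\end{example}

\begin{example}[Gauss map]
Our abstract theorems allow non-invertible maps. For the Gauss map and
a.e.\ $x$, the proportion of gaps longer than $s/N$ between the points
$x,\dots,T^{N-1}x$ tends to
\[
  \int_0^1h(y)e^{-sh(y)}\,dy,\qquad h(y)=\frac1{(1+y)\log2}.
\]
\end{example}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes the abstract setting. The results are
stated in Sections~\ref{sec:poisson} and \ref{sec:smooth}.
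Section~\ref{sec:freeze} contains the truncation and freezing lemmas.
The proofs for hitting, spacings and annuli occupy
Sections~\ref{sec:hit}--\ref{sec:annuli}, and Section~\ref{sec:verify}
verifies the tower condition.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting and notation}
Let $(X,d)$ be a closed, connected, smooth Riemannian manifold of
dimension $d_0$, with volume $m$. An interval is regarded as an arc of a
long circle. The map $T\colon X\to X$ is Borel and preserves a Borel
probability measure $\mu$. Balls are open, and are empty if the radius is
not positive. We write
\[
  p_k(t)=e^{-t}t^k/k!,\qquad q_k=p_0+\dots+p_k,
\]
and $a\lesssim b$ means $a=O(b)$.

We use two standard facts (see \cite[\S\S2.8--2.9]{Fe}). If $\mu'\le\mu$,
then $\mu'(B(y,r))/\mu(B(y,r))\to(d\mu'/d\mu)(y)$ as $r\to0$, for
$\mu$-a.e.\ $y$. Also, for $\mu$-a.e.\ $y$,
\begin{equation}\label{eq:lower}
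  \mu(B(y,r))\ge r^{d_0+1}\quad\text{for all small }r.
\end{equation}

\subsection{Main assumptions}
\begin{condD}[Tower with decorrelating base]
There are a countable set $\mathcal A$, a probability measure $\nu$ on
$\Omega=\mathcal A^{\Z}$ invariant under the shift $S$, a function
$R\colon\mathcal A\to\{1,2,\dots\}$ with
$\bar R=\int R(\omega_0)\,d\nu<\infty$, a measurable map
$\pi\colon\Omega\to X$, and $\theta\in(0,1)$, with the following
properties.
\begin{enumerate}[label=(\alph*)]
\item We have $T^{R(\omega_0)}\pi\omega=\pi S\omega$ almost surely, and
  \[
    \mu=\frac1{\bar R}\int\sum_{0\le\ell<R(\omega_0)}
    \delta_{T^\ell\pi\omega}\,d\nu(\omega).
  \]
\item There is $C_0$ such that
  $|\nu(A\cap B)-\nu(A)\nu(B)|\le C_0\theta^L\nu(A)$ whenever $L\ge1$, $A$
  depends on $(\omega_i)_{i\le0}$ and $B$ depends on $(\omega_i)_{i\ge L}$.
\item For each $a\in\mathcal A$ there is $C_a$ such that
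  $d(T^\ell\pi\omega,T^\ell\pi\omega')\le C_a\theta^L$ for
  $0\le\ell<R(a)$, whenever $\omega,\omega'$ lie in a fixed set of full
  measure, $\omega_0=a$, and $\omega_i=\omega_i'$ for $|i|\le L$.
\end{enumerate}
\end{condD}

\begin{condMone}[Positive dimension]
For $\mu$-a.e.\ $y$ there is $s>0$ such that $\mu(B(y,r))\le r^s$ for all
small $r$.
\end{condMone}

\begin{condMtwo}[Thin annuli]
For $\mu$-a.e.\ $y$ there is $K>1$ such that
\[
  \lim_{r\to0}
  \frac{\mu\bigl(B(y,r+r^K)\setminus B(y,r-r^K)\bigr)}{\mu(B(y,r))}=0.
\]
\end{condMtwo}

\subsection{Discussion of the assumptions}
Condition D makes $(X,T,\mu)$ a factor of the tower over $(\Omega,S,\nu)$
of height $R(\omega_0)$. In particular $\mu$ is ergodic. Only the base has
to mix. The height is merely integrable and may be periodic, and $\pi$
need not be injective.

Conditions M.1 and M.2 are pointwise, and are weaker than the uniform
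Frostman and annuli conditions of \cite{RS}. Both hold if $\mu\ll m$, by
Lebesgue's differentiation theorem. Under D and M.1 the measure is ergodic
and non-atomic, so the periodic points form a null set.

\section{Poisson laws}\label{sec:poisson}

\subsection{Laws for a single orbit}
\begin{theorem}\label{thm:orbit}
Assume Conditions D, M.1 and M.2. Let $r_N\colon X\to(0,\infty)$ be
$1$-Lipschitz functions such that
\[
  N\mu\bigl(B(y,r_N(y))\bigr)\to\tau(y)\in(0,\infty)
  \quad\text{for $\mu$-a.e.\ }y,
\]
and let $E$ be a Borel set. Then, for $\mu$-a.e.\ $x$ and all $k\ge0$,
\begin{gather}
  \mathcal N_N(x,k)\to\int_Xp_k(\tau)\,d\mu,\label{eq:main1}\\
  \mu\bigl\{y\in E:Z_N\bigl(x,B(y,r_N(y))\bigr)=k\bigr\}
  \to\int_Ep_k(\tau)\,d\mu.\label{eq:main2}
\end{gather}
\end{theorem}

The limit \eqref{eq:main2} is the analogue for balls of Poisson
genericity. The three corollaries below assume Conditions D, M.1 and M.2.

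\begin{corollary}[Averaged Poisson law]\label{cor:avg}
Let $d\mu=h\,dm$ and $r_N=sN^{-1/d_0}$ with $s>0$, and let $v$ be the
volume of the unit ball of $\R^{d_0}$. Then
$\mathcal N_N(x,k)\to\int p_k(vs^{d_0}h)\,h\,dm$ for $\mu$-a.e.\ $x$.
\end{corollary}

\begin{corollary}[Poisson law]\label{cor:pure}
Let $t>0$ and $r_N(y)=\inf\{r:\mu(B(y,r))\ge t/N\}$ for $N>t$. Then
$\mathcal N_N(x,k)\to p_k(t)$ for $\mu$-a.e.\ $x$.
\end{corollary}

\begin{corollary}[Gap distribution]\label{cor:gaps}
Let $T$ be an interval map and $d\mu=h\,dm$. Let
$\Delta_1,\dots,\Delta_{N-1}$ be the gaps between the points
$x,\dots,T^{N-1}x$, arranged in increasing order. For $\mu$-a.e.\ $x$ and
all $s>0$,
\[
  \frac1N\#\{i:N\Delta_i>s\}\to\int he^{-sh}\,dm.
\]
\end{corollary}

\begin{remark}
The pair correlation corresponds to the mean of the law
$\mathcal N_N(x,\cdot)$. We do not claim convergence of moments, so
Theorem~\ref{thm:orbit} complements \cite{BT} and does not contain it. We
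also obtain no rate of convergence.
\end{remark}

\subsection{The law for hitting}
\begin{theorem}\label{thm:hit}
Assume Conditions D, M.1 and M.2. For $\mu$-a.e.\ $y$, all $t>0$ and all
$k\ge0$,
\[
  \lim_{r\to0}\mu\bigl\{x:
  Z_{\lceil t/\mu(B(y,r))\rceil}(x,B(y,r))=k\bigr\}=p_k(t).
\]
\end{theorem}

The case $k=0$ is the exponential law for the first hitting time.

\section{Results for diffeomorphisms}\label{sec:smooth}
The first result requires neither hyperbolicity nor a Gibbs property.

\begin{theorem}[Thin annuli]\label{thm:annuli}
Let $T$ be a $C^2$ diffeomorphism of $X$, and let $\mu$ be an ergodic
invariant probability measure with $h_\mu(T)>0$. Then $\mu$ satisfies
Conditions M.1 and M.2, with $K$ independent of $y$.
\end{theorem}

\begin{theorem}\label{thm:smooth}
Every admissible measure of a $C^2$ diffeomorphism satisfies Conditions D,
M.1 and M.2. Hence Theorems~\ref{thm:orbit} and \ref{thm:hit} hold for it.
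\end{theorem}

\section{Truncation and freezing lemmas}\label{sec:freeze}
Conditions D, M.1 and M.2 are in force until the end of
Section~\ref{sec:orbit}, and $\EE$ denotes integration against $\nu$.

A \emph{configuration} is a finite multiset $P$ of points of $X$. We call
its elements \emph{entries}, and write $P(B)$ for the number of entries in
$B$. Fix a sequence of finite sets increasing to $\mathcal A$, and let $F$
be one of them. Define
\[
  P_j(\omega)=\{T^\ell\pi S^j\omega:0\le\ell<R(\omega_j)\}
  \quad\text{if }\omega_j\in F,
\]
and $P_j(\omega)=\emptyset$ otherwise. These configurations have boundedly
many entries. Implied constants may depend on $F$. By D(a),
\[
  \mu_F(B):=\bar R^{-1}\EE P_0(B)
\]
is a measure with $\mu_F\le\mu$. Its density $g_F=d\mu_F/d\mu$ increases
to $1$ almost everywhere as $F$ increases.

For each word of length $2L+1$ and positive measure, choose a
representative $\omega'$ of the corresponding central cylinder, in the set
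of full measure from D(c). Put $P_0^L=P_0(\omega')$ on that cylinder, and
$P_0^L=\emptyset$ on null cylinders. Let $P_j^L=P_0^L\circ S^j$, and let
$P_J^L$ and $P_J$ be the multiset unions over $j\in J$. Then $P_j^L$
depends only on $\omega_{j-L},\dots,\omega_{j+L}$. For large $L$, almost
surely,
\begin{equation}\label{eq:move}
  P_j^L\text{ is obtained by moving each entry of }P_j
  \text{ by at most }\theta^{L/2}.
\end{equation}

The next lemma is the form that freezing takes here. Cylinders play the
role of the cells in \cite[Lemma~7.1]{RS}.

\begin{lemma}[Freezing]\label{lem:freeze}
Let $\xi$ be a function of $\omega_a,\dots,\omega_b$, and let $\zeta$ be a
function of finitely many $\omega_i$ with $i\le a-L$ or $i\ge b+L$. For
every $\Phi$ with values in $[0,1]$,
\[
  \Bigl|\EE\Phi(\xi,\zeta)-\iint\Phi(\xi(\omega'),\zeta(\omega))
  \,d\nu(\omega)\,d\nu(\omega')\Bigr|\le3C_0\theta^L.
\]
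\end{lemma}

\begin{proof}
Split the coordinates involved into a left, a middle and a right block.
By two applications of D(b), their joint law is within $2C_0\theta^L$, in
total variation, of the product of the three marginals. A third
application replaces the product of the outer marginals by their joint
law.
\end{proof}

Let $\Omega_l$ be the set of $\omega$ such that, for all $l'\ge l$, every
entry of $P_0$ is at distance at least $\exp(-(l')^{1/3})$ from all other
entries of $P_{[-l',l']}$.

\begin{lemma}[Slow recurrence]\label{lem:slow}
The sets $\Omega_l$ increase to a set of full measure.
\end{lemma}

\begin{proof}
By M.1, the sets
$X_s=\{y:\mu(B(y,r))\le r^s/s\text{ for all }r\in(0,1)\}$ exhaust $X$
modulo a null set as $s\downarrow0$. Put $\eps_j=\exp(-|j|^{1/3})$. Let
$A_j$ be the event that an entry of $P_0$ lies in $X_s$ and at distance
less than $\eps_j$ from an entry of $P_j$.

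Let $|j|$ be large and $L=\lfloor|j|/3\rfloor$. On $A_j$, by
\eqref{eq:move}, some entry $p'$ of $P_0^L$ is within $\eps_j$ of a point
$y\in X_s$ and satisfies $P_j^L(B(p',3\eps_j))\ge1$. For a frozen $p'$ of
this kind, the last event has probability at most
$\bar R\mu(B(y,5\eps_j))$. Lemma~\ref{lem:freeze} therefore gives
$\nu(A_j)\lesssim\eps_j^s/s+\theta^L$, which is summable.

By the Borel--Cantelli lemma, almost surely $P_0$ and $P_j$ are
$\eps_j$-separated for all large $|j|$. The finitely many remaining
distances are positive, since two coinciding entries would give a periodic
point.
\end{proof}

Define $\mu_{F,l}(B)=\bar R^{-1}\EE[P_0(B)\one_{\Omega\setminus\Omega_l}]$.
By Lemma~\ref{lem:slow}, its density $g_{F,l}=d\mu_{F,l}/d\mu$ decreases
to $0$ almost everywhere as $l\to\infty$. Call $y$ \emph{typical} if
\eqref{eq:lower}, M.1 and M.2 hold at $y$, the differentiation theorem
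holds at $y$ for all $\mu_F$ and $\mu_{F,l}$, and the densities converge
at $y$ as just described. Almost every point is typical.

From now on we attach to $N$ the quantities
\[
  n=\lfloor N/\bar R\rfloor,\qquad L=\lceil(\log N)^2\rceil,\qquad
  \delta=\theta^{L/2}.
\]
Thus $\delta$ decays faster than every power of $N$, whereas
$\exp(-(3L)^{1/3})$ decays more slowly than every power. Suppose that $y$
is typical, $N\to\infty$ and $N\mu(B(y,r))\to t\in(0,\infty)$. By M.1, $r$
is bounded below by a power of $N$, so $6\delta\le r^K$ eventually. By
\eqref{eq:lower} and M.2,
\begin{equation}\label{eq:scale}
  r\le N^{-1/(d_0+2)}\text{ eventually},\qquad
  N\mu(B(y,r\pm6\delta))\to t.
\end{equation}

\section{Proof of the Poisson law for hitting}\label{sec:hit}

\subsection{The law on the base}
We use the Chen--Stein bound in the following form.

\begin{theorem}[{\cite[Theorem~1]{AGG}}]\label{thm:AGG}
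Let $(I_j)_{j\in J}$ be finitely many indicator variables, and let
$j\in U_j\subset J$. The total variation distance between $\sum I_j$ and
the Poisson law with the same mean is at most $2(b_1+b_2+b_3)$, where
\begin{gather*}
  b_1=\sum_j\sum_{i\in U_j}\EE I_i\,\EE I_j,\qquad
  b_2=\sum_j\sum_{i\in U_j\setminus\{j\}}\EE I_iI_j,\\
  b_3=\sum_j\EE\bigl|\EE[I_j-\EE I_j\mid I_i,\ i\notin U_j]\bigr|.
\end{gather*}
\end{theorem}

\begin{proposition}\label{prop:base}
Let $y$ be typical, and let $N\to\infty$ and $r\to0$ with
$N\mu(B(y,r))\to t\in(0,\infty)$. Then
\[
  \nu\{P_J^L(B)=k\}\to p_k(g_F(y)t).
\]
The convergence is uniform over Borel sets $B$ with
$B(y,r-5\delta)\subset B\subset B(y,r+5\delta)$, and over sets
$J\subset[0,n)$ omitting at most $6L$ integers.
\end{proposition}

\begin{proof}
Let $\xi_j=P_j^L(B)$. By \eqref{eq:move}, $\EE\xi_0$ lies between the two
numbers $\bar R\mu_F(B(y,r\pm6\delta))$. Hence $n\EE\xi_0\to g_F(y)t$ by
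\eqref{eq:scale}.

\step1{removing short returns}
Let $I_j$ be the indicator of the event that $\xi_j=1$ and $\xi_i=0$ for
$0<|i-j|\le3L$. Then $I_j\le\xi_j$. If $I_0\ne\xi_0$, then $B(y,r+6\delta)$
contains an entry of $P_0$ and another entry of $P_{[-3L,3L]}$. For fixed
$l$ and large $N$, this forces $\omega\notin\Omega_l$, by \eqref{eq:scale}.
Therefore
\[
  \limsup n\EE(\xi_0-I_0)\le\lim N\mu_{F,l}(B(y,r+6\delta))=g_{F,l}(y)t.
\]
Letting $l\to\infty$ gives $n\EE(\xi_0-I_0)\to0$. It thus suffices to
treat $\sum_{j\in J}I_j$, whose mean tends to $g_F(y)t$.

\step2{Poisson approximation}
Take $U_j=\{i\in J:|i-j|<9L\}$. Since $\EE I_j\lesssim1/N$, we have
$b_1\lesssim L/N$. If $0<|i-j|\le3L$, then $I_iI_j=0$. If $|i-j|>3L$, then
Lemma~\ref{lem:freeze} gives
\[
  \EE I_iI_j\le\nu\{\xi_i\ge1,\ \xi_j\ge1\}\lesssim N^{-2}+\theta^L.
\]
So $b_2\lesssim L/N+NL\theta^L$. Finally, $I_j$ depends only on the
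coordinates in $[j-4L,j+4L]$, and the same lemma gives
$b_3\lesssim N\theta^L$. Theorem~\ref{thm:AGG} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hit}}
Let $y$ be typical, $B=B(y,r)$ and $N=\lceil t/\mu(B)\rceil$. Choose
$(\omega,\ell)$ according to the invariant probability measure of the
tower, so that $x=T^\ell\pi\omega$ has law $\mu$. The law of $\omega$ has
density $R(\omega_0)/\bar R$ with respect to $\nu$. The variable
$Z'=P^L_{[2L,n)}(B)$ depends only on $(\omega_i)_{i\ge L}$. By D(b) and
Proposition~\ref{prop:base}, it is asymptotically Poisson with mean
$g_F(y)t$.

Fix $\eps\in(0,1/2)$. The orbit of $x$ enters column $i\ge1$ at time
$t_i=R(\omega_0)+\dots+R(\omega_{i-1})-\ell$. We have $Z_N(x,B)=Z'$ unless
one of the following occurs.
\begin{enumerate}[label=(\roman*)]
\item $t_{2L}>\eps N$ or $|t_n-N|>\eps N$.
\item $T^jx\in B$ for some $j$ with $0\le j\le\eps N$ or $|j-N|\le\eps N$.
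\item $T^jx\in B(y,r+\delta)\setminus B(y,r-\delta)$ for some $j<2N$.
\item $T^jx\in B$ at a time $j<2N$ when the current symbol is not in $F$.
\end{enumerate}
Event (i) has probability $o(1)$ by the ergodic theorem. By stationarity
and \eqref{eq:scale}, the other three have total probability at most
$3\eps t+2t(1-g_F(y))+o(1)$. Let $r\to0$, then $\eps\to0$, and then let
$F$ increase to $\mathcal A$. \qed

\section{Proof of the laws for a single orbit}\label{sec:orbit}
Fix $k$. For a configuration $P$ and a Borel function $\rho\colon X\to\R$,
let $\Gamma(P,\rho)$ be the number of entries $p$ of $P$ such that
$B(p,\rho(p))$ contains at most $k$ of the other entries. Let
\[
  \Lambda(P,\rho)=N\mu\{y\in E:P(B(y,\rho(y)))\le k\}.
\]
By \eqref{eq:scale}, we may exhaust $E$ by smaller sets and assume that,
for some $t_0$,
\begin{equation}\label{eq:t0}
  N\mu\bigl(B(y,r_N(y)+3\delta)\bigr)\le t_0
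  \quad\text{for all }y\in E\text{ and }N\ge t_0.
\end{equation}
We write $Q=P_{[0,n)}$ and $Q^L=P^L_{[0,n)}$.

\subsection{Averaging the hitting laws}
\begin{lemma}\label{lem:mean}
For either sign,
\begin{align*}
  N^{-1}\EE\Gamma(Q^L,r_N\pm3\delta)&\to\int_Xq_k(g_F\tau)g_F\,d\mu,\\
  N^{-1}\EE\Lambda(Q^L,r_N\pm3\delta)&\to\int_Eq_k(g_F\tau)\,d\mu.
\end{align*}
\end{lemma}

\begin{proof}
Let $e_N(y)$ be the supremum of
$|\nu\{P_J^L(B)\le k\}-q_k(g_F(y)\tau(y))|$ over the sets $B$ and $J$
allowed in Proposition~\ref{prop:base}, with $r=r_N(y)$. By monotonicity
only the two extreme balls matter, so $e_N$ is measurable. The proposition
and dominated convergence give $\int e_N\,d\mu\to0$. The second limit now
follows from Fubini's theorem.

For the first, write $B_{p'}=B(p',r_N(p')\pm3\delta)$. If
$d(p,p')\le\delta$, then
\begin{equation}\label{eq:sandwich}
  B(p,r_N(p)-5\delta)\subset B_{p'}\subset B(p,r_N(p)+5\delta).
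\end{equation}
Fix $i\in[0,n)$ and put $J_i=\{j\in[0,n):|j-i|\ge3L\}$. With probability
$1-o(1)$, uniformly in $i$, we have $S^i\omega\in\Omega_{3L}$ and
$r_N(p)\le N^{-1/(d_0+2)}$ for all entries $p$ of $P_i$. In that case, for
each entry $p'$ of $P_i^L$, all other entries of $Q^L$ in $B_{p'}$ come
from $P^L_{J_i}$. The expected contribution of $P_i^L$ to $\Gamma$ is
therefore
\[
  \EE\sum_{p'\in P_i^L}\one\{P^L_{J_i}(B_{p'})\le k\}+o(1).
\]
We now freeze the centres. By Lemma~\ref{lem:freeze}, this equals
\[
  \int\sum_{p'\in P_i^L(\omega')}
  \nu\{P^L_{J_i}(B_{p'})\le k\}\,d\nu(\omega')+o(1).
\]
Let $p$ be the entry of $P_i(\omega')$ corresponding to $p'$. By
\eqref{eq:sandwich}, the summand is within $e_N(p)$ of
$q_k(g_F(p)\tau(p))$. So the contribution is
$\bar R\int q_k(g_F\tau)\,d\mu_F+o(1)$, uniformly in $i$. Sum over $i$ and
use $n\bar R/N\to1$.
\end{proof}

\subsection{Stability and concentration}
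\begin{lemma}\label{lem:stable}
Adding one entry to $P$ changes $\Gamma(P,\rho)$ by $O(1)$, uniformly in
$P$ and $\rho$. The same holds for $\Lambda(P,\rho)$ if $N\ge t_0$ and
$\rho\le r_N+3\delta$.
\end{lemma}

\begin{proof}
Let $z$ be the new entry. The map $\exp_z$ is $M$-Lipschitz on vectors of
length at most $\operatorname{diam}X$, with $M$ independent of $z$. Cover
the unit sphere of $T_zX$ by boundedly many closed caps of diameter at
most $1/M$. The \emph{cone} over a cap is the set of points reached from
$z$ by a minimal geodesic with initial direction in the cap. The cones
cover $X$.

Let $p,q$ lie in one cone, with $d(q,z)\le d(p,z)$. Let $q'$ be the point
at distance $d(q,z)$ from $z$ on the geodesic to $p$. Then
$d(q,q')\le d(q,z)$, and hence $d(p,q)\le d(p,z)$. Thus
\begin{equation}\label{eq:cone}
  z\in B(p,\rho(p))\implies q\in B(p,\rho(p)).
\end{equation}

An old entry $p$ changes its contribution to $\Gamma$ only if its ball
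contains $z$ and exactly $k$ other old entries. Applying \eqref{eq:cone}
to the farthest such entry in a cone shows that the cone contains at most
$k+1$ of them. Similarly, the part of $\{y\in E:z\in B(y,\rho(y))\}$ in
one cone is an increasing union of sets, each contained in a ball
$B(y,\rho(y))$ with $y\in E$. By \eqref{eq:t0}, its measure is at most
$t_0/N$.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $W_N$ be $\Gamma(Q^L,r_N\pm3\delta)$ or $\Lambda(Q^L,r_N\pm3\delta)$.
Then $(W_N-\EE W_N)/N\to0$ almost surely.
\end{lemma}

\begin{proof}
The variable $W_N$ is a function of the word
$\omega_{-L}\cdots\omega_{n+L}$, defined on all words, and
$|W_N|\lesssim N$. One symbol affects at most $2L+1$ of the $P_j^L$. By
Lemma~\ref{lem:stable}, changing it changes $W_N$ by $O(L)$.

Overwrite $\omega_i,\dots,\omega_{i+L-1}$ by a fixed symbol. This changes
$W_N$ by $O(L^2)$. By D(b), the conditional expectations of the modified
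variable given $\omega_{-L},\dots,\omega_i$ and given
$\omega_{-L},\dots,\omega_{i-1}$ differ by $O(N\theta^L)$. So the Doob
martingale of $W_N$ has increments $O(L^2)$. Azuma's inequality gives
\[
  \nu\{|W_N-\EE W_N|>\eps N\}\le2\exp(-c\eps^2N/L^4)
\]
for some $c>0$, and this is summable in $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:orbit} and its corollaries}
\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Since $r_N$ is $1$-Lipschitz, \eqref{eq:move} gives
\[
  \Gamma(Q^L,r_N+3\delta)\le\Gamma(Q,r_N)\le\Gamma(Q^L,r_N-3\delta).
\]
By Lemmas~\ref{lem:mean} and \ref{lem:conc},
$\Gamma(Q,r_N)/N\to\int q_k(g_F\tau)g_F\,d\mu$ almost surely.

Let $x=T^\ell\pi\omega$ with $\ell<R(\omega_0)$, and put
$O_N=\{x,\dots,T^{N-1}x\}$. By the ergodic theorem, for a.e.\ $\omega$ the
configurations $O_N$ and $Q$ differ by $(1-\mu_F(X)+o(1))N$ insertions and
deletions. Hence
\[
  \limsup_{N\to\infty}\Bigl|\frac{\Gamma(O_N,r_N)}N
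  -\int q_k(g_F\tau)g_F\,d\mu\Bigr|\le C(1-\mu_F(X)),
\]
where the constant $C$ from Lemma~\ref{lem:stable} does not depend on $F$.
Letting $F$ increase, we obtain
$\sum_{j\le k}\mathcal N_N(x,j)\to\int q_k(\tau)\,d\mu$. By D(a), this
holds for $\mu$-a.e.\ $x$, which proves \eqref{eq:main1}. The same
inequalities hold for $\Lambda$ and give \eqref{eq:main2}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:avg} and \ref{cor:pure}]
In the first case $\tau=vs^{d_0}h$, by differentiation. In the second,
$r_N$ is positive because $\mu$ has no atoms. It is $1$-Lipschitz by the
triangle inequality, and it tends to $0$ on the support of $\mu$. The open
ball of radius $r_N(y)$ has mass at most $t/N$, and the closed ball has
mass at least $t/N$. So M.2 gives $\tau=t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
Fix a rational $s>0$, and let $U_N=\bigcup_{j<N}B(T^jx,s/(2N))$. Apply
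\eqref{eq:main2} with $k=0$ to the sets of a countable generating algebra,
and approximate $1/h$ in $L^1(\mu)$ by simple functions. For a.e.\ $x$,
this gives
\[
  m(U_N\cap\{h>0\})\to\int(1-e^{-sh})\,dm.
\]
If $A\subset\{h=0\}$ is compact, with $\eps$-neighbourhood $A_\eps$, then
$\limsup m(U_N\cap A)\le s\mu(A_\eps)$ by the ergodic theorem. Letting
$\eps\to0$ and exhausting $\{h=0\}$ shows that $m(U_N\cap\{h=0\})\to0$.
Consequently
\[
  \frac1N\sum_i\min\{N\Delta_i,s\}=m(U_N)-\frac sN\to\int(1-e^{-sh})\,dm.
\]
The left side is increasing and concave in $s$, and the limit is
differentiable. So the convergence extends to all $s>0$, and the right
derivatives converge too.
\end{proof}

\section{Proof of the thin annuli theorem}\label{sec:annuli}
In this section $T$ and $\mu$ are as in Theorem~\ref{thm:annuli}.
Condition D is not assumed, and the letters $m$ and $n$ denote arbitrary
integers. We embed $X$ isometrically in some $\R^D$.

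Let $\lambda_i$ be the distinct Lyapunov exponents and $E_i(x)$ the
Oseledets spaces. Almost every $x$ is \emph{regular}, meaning that
\begin{equation}\label{eq:oseledets}
  |DT_x^{-m}u|=e^{-(\lambda_i+o(1))m}|u|
  \quad\text{uniformly in }u\in E_i(x),
\end{equation}
and that the Oseledets projections at $T^{-m}x$ have norm $e^{o(m)}$. Let
$2c$ be the minimum of the positive exponents and of the gaps between
distinct exponents. Put
\[
  \chi(x,x')=-\limsup_{m\to\infty}\frac1m\log|T^{-m}x'-T^{-m}x|.
\]

By Ledrappier and Strelcyn \cite{LS} and Ledrappier and Young \cite{LY},
there is a measurable partition $\eta$ with the following properties,
modulo null sets.
\begin{itemize}
\item Its atoms lie in unstable manifolds, so $\chi(x,x')>0$ for
  $x'\in\eta(x)$.
\item The partitions $T^{-m}\eta$ increase to the partition into points.
\item $H_\mu(T^{-1}\eta\mid\eta)=h_\mu(T)$.
\end{itemize}
Let $\mu_x$ be the conditional measure on $\eta(x)$, and let
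$\mathcal F_m$ be the $\sigma$-algebra of $T^{-m}\eta$. Since the entropy
is positive, the $\mu_x$ are not almost all point masses. Since it is
finite, $(T^{-1}\eta)(x)$ has positive $\mu_x$-measure for a.e.\ $x$, and
so
\begin{equation}\label{eq:ac}
  (T^{-1})_*\mu_{Tx}\ll\mu_x.
\end{equation}

\subsection{The directions seen by the measure}
We first recall a linearisation of Perron type, with its proof.

\begin{lemma}\label{lem:perron}
Let $x$ be regular, $x'\ne x$ and $\chi=\chi(x,x')>0$. Then
$\chi=\lambda_i$ for some $i$, and there is a unique
$u\in E_i(x)\setminus\{0\}$ such that
\[
  T^{-m}x'-T^{-m}x=DT_x^{-m}u+O(e^{-(\chi+c)m}).
\]
\end{lemma}

\begin{proof}
As $T$ is Lipschitz, $\chi<\infty$. For large $m$, let
$u_m=\exp^{-1}_{T^{-m}x}(T^{-m}x')$. Then
\[
  T^{-m}x'-T^{-m}x=u_m+O(|u_m|^2),\qquad
  u_{m+1}=DT^{-1}u_m+O(|u_m|^2).
\]
Let $w_m^i$ be the component of $DT^mu_m$ in $E_i(x)$. Regularity gives
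\[
  |w^i_m|\le e^{(\lambda_i-\chi+o(1))m},\qquad
  |w^i_{m+1}-w^i_m|\le e^{(\lambda_i-2\chi+o(1))m}.
\]
If $\lambda_i<2\chi$, then $w_m^i$ has a limit $w^i$, which vanishes when
$\lambda_i<\chi$. If $\lambda_i\ge2\chi$, put $w^i=0$. In either case,
summing the increments gives
$|w_m^i-w^i|\le e^{(\lambda_i-2\chi+o(1))m}$. Hence
\[
  u_m=\sum_{\chi\le\lambda_i<2\chi}DT_x^{-m}w^i+O(e^{-(2\chi-o(1))m}).
\]
By the definition of $\chi$, there must be $i$ with $\lambda_i=\chi$ and
$w^i\ne0$. Take $u=w^i$. The choice of $c$ gives the error term, and
\eqref{eq:oseledets} gives uniqueness.
\end{proof}

Let $\lambda$ be the smallest value that $\chi(x,x')$ takes with positive
probability under $d\mu_x(x')\,d\mu(x)$. It is finite, so it is a positive
Lyapunov exponent, and $\lambda\ge2c$. Write $E_\lambda$ for its Oseledets
space. For almost every pair there is a unique
$\sigma(x,x')\in E_\lambda(x)$ such that
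\begin{equation}\label{eq:secant}
  T^{-m}x'-T^{-m}x=DT_x^{-m}\sigma(x,x')+O(e^{-(\lambda+c)m}),
\end{equation}
with a constant depending on the pair. It is non-zero exactly when
$\chi(x,x')=\lambda$.

Let $V(x)$ be the smallest linear subspace containing $\sigma(x,x')$ for
$\mu_x$-a.e.\ $x'$. It is the range of the matrix
$\int\sigma\sigma^{\mathsf T}(1+|\sigma|^2)^{-1}\,d\mu_x$, so it depends
measurably on $x$.

\begin{lemma}\label{lem:V}
For $\mu$-a.e.\ $o$, we have $V(o)\ne\{0\}$ and the following holds.
\begin{enumerate}[label=(\roman*)]
\item The law of $\sigma(o,\cdot)$ under $\mu_o$ is not carried by a
  proper affine subspace of $V(o)$.
\item For $\mu_o$-a.e.\ $z$, every unit vector of $V(T^{-m}z)$ is within
  $O(e^{-cm/2})$ of $DT_o^{-m}V(o)$, with a constant depending on $(o,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Uniqueness in \eqref{eq:secant} gives $\sigma(Tx,Tx')=DT_x\sigma(x,x')$.
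With \eqref{eq:ac}, this yields $V(Tx)\subset DT_xV(x)$. By ergodicity,
$\dim V$ is almost everywhere equal to a constant $q$, and the inclusion
is an equality. The choice of $\lambda$ gives $q\ge1$.

Take a typical $o$. Let $Y$ be a set of full $\mu_o$-measure on which
$\sigma(o,\cdot)$ is defined and takes values in $V(o)$. For
$\mu_o$-a.e.\ $z\in Y$ we have $\mu_z=\mu_o$, so there are
$z_1,\dots,z_q\in Y$ such that the vectors $\sigma(z,z_j)$ form a basis of
$V(z)$. Define a linear map $H\colon V(z)\to V(o)$ by
\[
  H\sigma(z,z_j)=\sigma(o,z_j)-\sigma(o,z).
\]
Applying \eqref{eq:secant} to the pairs $(z,z_j)$, $(o,z_j)$ and $(o,z)$,
we obtain
\begin{equation}\label{eq:holonomy}
  |DT_z^{-m}u-DT_o^{-m}Hu|\lesssim e^{-(\lambda+c)m}|u|
  \qquad(u\in V(z)).
\end{equation}
By \eqref{eq:oseledets}, $H$ is injective, and hence onto. So
$\sigma(o,Y)$ affinely spans $V(o)$. As $Y$ was arbitrary, this proves
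(i). A unit vector of $V(T^{-m}z)$ has the form $DT_z^{-m}u$ with
$u\in V(z)$ and $|u|\le e^{(\lambda+o(1))m}$. Thus \eqref{eq:holonomy}
also proves (ii).
\end{proof}

\subsection{Decay near transverse hypersurfaces}
\begin{proposition}\label{prop:decay}
There are $\kappa\in(0,1]$ and Borel sets $G_1\subset G_2\subset\cdots$,
whose union has full measure, with the following property. Fix $j$ and
$M$. For all sufficiently small $\eps$, and every $C^2$ function
$f\colon\R^D\to\R$ with first and second derivatives bounded by $M$,
\[
  \mu\bigl\{x\in G_j:|f(x)|\le\eps,\
  \|Df_x|_{V(x)}\|\ge\eps^\kappa\bigr\}\le\eps^\kappa.
\]
\end{proposition}

The idea is that, inside an atom of $T^{-m}\eta$, this set is confined to
a thin slab in the coordinate $\sigma$. It therefore loses a definite
proportion of mass at a positive proportion of the times $m$.

\begin{proof}
\step1{coordinates on the atoms}
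By measurable selection, choose in almost every atom $\eta(z)$ a regular
point $o=o(z)$ for which Lemma~\ref{lem:V} holds. Put
$\Psi(z)=\sigma(o(z),z)$. For almost every atom there is $\gamma\in(0,1)$
such that
\begin{equation}\label{eq:slab}
  \mu_o\{|\langle\Psi,e\rangle-t|\le\gamma\}\le1-\gamma
  \quad\text{for all unit }e\in V(o)\text{ and }t\in\R.
\end{equation}
Otherwise, slabs of width tending to $0$ and mass tending to $1$ would
accumulate on a hyperplane of full mass, contradicting
Lemma~\ref{lem:V}(i). Fix $\gamma$ so that \eqref{eq:slab} holds on atoms
of total measure at least $3/4$.

The $\sigma$-algebras $\mathcal F_k$ generate. So we can find $k\ge1$ and
an $\mathcal F_k$-measurable $\Psi'\colon X\to\R^D$ for which
$B=\{|\Psi-\Psi'|>\gamma/4\}$ has measure as small as we wish. We arrange
that $\mu(B)<\gamma/16$, and that the union $Y'$ of the atoms satisfying
both \eqref{eq:slab} and $\mu_o(B)\le\gamma/2$ has measure at least $2/3$.

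Let $Y$ be the set of $z\notin B$ such that, with $o=o(z)$ and for all
$m\ge0$:
\begin{enumerate}[label=(\alph*)]
\item $|T^{-m}z-T^{-m}o-DT_o^{-m}\Psi(z)|\le Ce^{-(\lambda+c)m}$;
\item $|T^{-m}z-T^{-m}o|\le Ce^{-(\lambda-c/4)m}$;
\item $|DT_o^{-m}u|\ge C^{-1}e^{-(\lambda+c/4)m}|u|$ for $u\in V(o)$;
\item unit vectors of $V(T^{-m}z)$ are within $Ce^{-cm/2}$ of
  $DT_o^{-m}V(o)$.
\end{enumerate}
By \eqref{eq:secant}, \eqref{eq:oseledets} and Lemma~\ref{lem:V}(ii), we
can fix $C$ so that $\mu(Y)>1-\gamma/8$. Then $\mu(Y\cap Y')>1/2$.

Let $G_j$ be the set of $x$ such that, for all $n\ge j$, at least $n/2$ of
the times $m\in[n,2n)$ satisfy $T^mx\in Y\cap Y'$, and at most
$\gamma n/8$ of them satisfy $T^mx\notin Y$. By Birkhoff's theorem, these
sets increase to a set of full measure.

\step2{confinement to slabs}
Let $n=\lfloor\log(1/\eps)/(2\lambda+2c)\rfloor$, and let $A$ be the set
in the statement. If $\kappa$ is small in terms of $c$ and $\lambda$,
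then for $x\in A$ and $m\in[n,2n)$,
\begin{equation}\label{eq:onA}
  |f(x)|\le e^{-(\lambda+c)m},\qquad\|Df_x|_{V(x)}\|\ge e^{-cm/4}.
\end{equation}
For almost every $x\in X$, put
\[
  o=o(T^mx),\qquad p=T^{-m}o,\qquad
  \phi=Df_p\circ DT_o^{-m}|_{V(o)}.
\]
When $\phi\ne0$, write $\phi=\|\phi\|\langle\cdot,e\rangle$ with $e$ a
unit vector of $V(o)$, and put $t=-f(p)/\|\phi\|$. All these are
$\mathcal F_m$-measurable functions of $x$. Hence the set
\[
  H_m=\{x:\phi\ne0,\ |\langle\Psi'(T^mx),e\rangle-t|\le\gamma/2\}
\]
belongs to $\mathcal F_{m+k}$. By the definition of $Y'$ and the
invariance of $\mu$,
\begin{equation}\label{eq:hole}
  \mu(H_m\mid\mathcal F_m)\le1-\gamma/2\quad\text{on }T^{-m}Y'.
\end{equation}

We claim that $A\cap T^{-m}Y\subset H_m$ when $n$ is large. Let $x$ belong
to the left side. By (b), (d) and \eqref{eq:onA}, the restriction of
$Df_p$ to $DT_o^{-m}V(o)$ has norm at least $\frac12e^{-cm/4}$. By (c),
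\[
  \|\phi\|\ge(2C)^{-1}e^{-(\lambda+c/2)m}.
\]
Since $2(\lambda-c/4)\ge\lambda+c$, Taylor's formula with (a), (b) and
\eqref{eq:onA} gives
\[
  |f(p)+\phi(\Psi(T^mx))|\lesssim e^{-(\lambda+c)m},
\]
with a constant depending only on $C$ and $M$. Dividing by $\|\phi\|$, we
get $|\langle\Psi(T^mx),e\rangle-t|\lesssim e^{-cm/2}$, which is at most
$\gamma/4$ for large $n$. As $T^mx\notin B$, the claim follows.

\step3{a martingale estimate}
Define
\[
  D_m=\one_{T^{-m}Y'}\bigl(\one_{H_m}-\mu(H_m\mid\mathcal F_m)\bigr).
\]
Then $|D_m|\le1$, $D_m$ is $\mathcal F_{m+k}$-measurable, and its
conditional mean given $\mathcal F_m$ is zero. Let $x\in A$. By the claim
and \eqref{eq:hole}, $D_m(x)\ge\gamma/2$ if $T^mx\in Y\cap Y'$. Also
$D_m(x)=0$ if $T^mx\notin Y'$. Since $x\in G_j$,
\[
  \sum_{n\le m<2n}D_m(x)\ge\frac{\gamma n}4-\frac{\gamma n}8
  =\frac{\gamma n}8.
\]
Along each residue class modulo $k$, the $D_m$ are martingale differences.
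Azuma's inequality gives $\mu(A)\le k\exp(-\gamma^2n/(128k^2))$. This is
at most $\eps^\kappa$ for small $\eps$, provided that $\kappa$ is small in
terms of $\gamma$, $k$, $\lambda$ and $c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:annuli}}
By the Brin--Katok theorem \cite{BK}, Bowen balls of length $n$ and small
fixed radius around a typical point have exponentially small measure.
Since $T$ is Lipschitz, they contain metric balls of radius $e^{-O(n)}$.
This proves M.1. We turn to M.2.

\step1{localisation}
Let $\Theta$ be a smooth, compactly supported function on
$\R^D\times\R^D$ with $\Theta(y,x)=d(y,x)^2$ for nearby $x,y\in X$. On the
diagonal, $\partial_y\partial_x\Theta(w,v)=-2\langle w,v\rangle$ for
tangent vectors $w$ and $v$. Choose measurably a unit vector
$v(x)\in V(x)$. Split each $G_j$ into finitely many Borel sets $G$ on
which $x$ and $v(x)$ vary so little that, for all $x,y\in G$,
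\begin{equation}\label{eq:mixed}
  \Theta(y,x)=d(y,x)^2,\qquad
  \bigl|\partial_y\partial_x\Theta(y,x)(v(y),v(x))\bigr|\ge1.
\end{equation}
It suffices to prove M.2 at almost every point of one such $G$.

\step2{pairs of annuli}
For small $\eps$ and $y\in G$, let $A_y$ be a set of largest measure among
\[
  \{x\in G:|\Theta(y,x)-a|\le\eps\},\qquad a\in\eps\Z.
\]
Only finitely many $a$ are relevant, so the maximiser $a(y)$ can be chosen
measurably. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
  \Bigl(\int_G\mu(A_y)\,d\mu(y)\Bigr)^2
  \le\mu^{\otimes3}\{(x,y,y')\in G^3:x\in A_y\cap A_{y'}\}.
\end{equation}
Consider the two functions
\begin{align*}
  f_{y,y'}(x)&=\Theta(y,x)-\Theta(y',x)-a(y)+a(y'),\\
  g_{x,y}(y')&=\partial_x\Theta(y,x)v(x)-\partial_x\Theta(y',x)v(x).
\end{align*}
Their first and second derivatives are uniformly bounded. Moreover,
$g_{x,y}(y')$ is the derivative of $f_{y,y'}$ at $x$ in the direction
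$v(x)$.

Every triple in \eqref{eq:CS} satisfies $|f_{y,y'}(x)|\le2\eps$. Those
with $|g_{x,y}(y')|\ge(2\eps)^\kappa$ have measure at most
$(2\eps)^\kappa$, by Proposition~\ref{prop:decay} applied in the variable
$x$. For the others, fix $x$ and $y$. By \eqref{eq:mixed}, the derivative
of $g_{x,y}$ at $y'$ in the direction $v(y')$ has modulus at least $1$.
Proposition~\ref{prop:decay}, now in the variable $y'$, bounds their
measure by $(2\eps)^{\kappa^2}$. Therefore
\begin{equation}\label{eq:average}
  \int_G\mu(A_y)\,d\mu(y)\lesssim\eps^{\kappa^2/2}.
\end{equation}

\step3{all radii}
Apply Markov's inequality and the Borel--Cantelli lemma to
\eqref{eq:average} along $\eps=2^{-i}$. For a.e.\ $y\in G$, we get
$\mu(A_y)\le\eps^{\kappa^2/4}$ for all large $i$.

Fix $K>4(d_0+1)/\kappa^2$ and write
$A(y,r)=B(y,r+r^K)\setminus B(y,r-r^K)$. For small $r$, we have
$|\Theta(y,x)-r^2|\le r^K/2$ on $A(y,r)\cap G$. Choose $\eps=2^{-i}$ in
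$[r^K,2r^K)$, and $a\in\eps\Z$ nearest to $r^2$. By the maximality of
$A_y$ and \eqref{eq:lower},
\[
  \mu(A(y,r)\cap G)\le(2r^K)^{\kappa^2/4}=o\bigl(\mu(B(y,r))\bigr).
\]
Almost every $y\in G$ is a density point of $G$, so also
$\mu(A(y,r)\setminus G)=o(\mu(B(y,r+r^K)))$. Since
$\mu(B(y,r+r^K))\le\mu(B(y,r))+\mu(A(y,r))$, the two estimates give
$\mu(A(y,r))=o(\mu(B(y,r)))$. \qed

\section{Verification of the tower condition}\label{sec:verify}
This section only assembles known results. We use throughout that a
Gibbs--Markov map with full branches has an exponentially $\psi$-mixing
symbolic process \cite{AD}. Its two-sided extension therefore satisfies
D(b).

\subsection{Proof of Theorem~\ref{thm:smooth}}
Conditions M.1 and M.2 follow from Theorem~\ref{thm:annuli}. For
Condition D we quote two theorems.
\begin{enumerate}[label=(\Alph*)]
\item (Sarig \cite{Sa13}, Ben Ovadia \cite{BO}.)
  Let $\mu$ be ergodic and hyperbolic, with positive entropy. There are a
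  two-sided countable Markov shift $\Sigma$ and a H\"older map
  $\hat\pi\colon\Sigma\to X$, intertwining the shift with $T$, such that
  $\mu$ has an ergodic lift $\hat\mu$. Every ergodic measure on $\Sigma$
  projects to a hyperbolic measure with the same entropy. The unstable
  Oseledets spaces of these measures are given by a H\"older family $E^u$
  over $\Sigma$.
\item (Buzzi and Sarig \cite{BS}; see \cite{Sa11} for the reduction to
  one-sided shifts.)
  Let $\hat\mu$ be an equilibrium measure of a bounded H\"older potential
  on a transitive countable Markov shift of finite entropy. Then the
  conditional probability $g(x)=\hat\mu(x_0\mid x_1,x_2,\dots)$ has a
  positive version such that $\log g$ oscillates by $O(\theta^n)$ on
  cylinders of length $n\ge2$, for some $\theta<1$.
\end{enumerate}

If $\mu$ is an equilibrium state for $\varphi$ on $X$, then by (A) its
lift is an equilibrium measure for $\varphi\circ\hat\pi$. If $\mu$ is an
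SRB measure, then Ruelle's inequality and the entropy formula \cite{LS}
show that its lift is an equilibrium measure for the bounded H\"older
potential $-\log|\det DT|_{E^u}|$. For a basic set, use Bowen's finite
coding \cite{Bo} in place of (A). In each case the ergodic lift lives on a
transitive component, so (B) applies.

Choose a state $a$ with $\hat\mu[a]>0$. Let $\mathcal A$ be the set of
first return loops at $a$, and let $R$ be the length of a loop. Let $\nu$
be the law of the sequence of loops under $\hat\mu(\cdot\mid[a])$, and let
$\pi$ be induced by $\hat\pi$. Kac's formula gives $\bar R<\infty$ and
D(a). Sequences with the same loops for $|i|\le L$ agree on the central
loop and on at least $L$ further symbols on either side. So D(c) follows
from the H\"older continuity of $\hat\pi$. Finally, summing the
oscillations of $\log g$ along a loop shows that the induced one-sided
shift, which has full branches, is Gibbs--Markov. This gives D(b). \qed

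\subsection{Interval maps}
Suppose that $\mu$ is obtained from a uniformly expanding induced map
$T^R$ that is Gibbs--Markov with full branches. Suppose also that $R$ is
integrable and that $T^\ell$, $\ell<R$, is Lipschitz on each branch. Let
$\omega$ be the two-sided itinerary process, and let $\pi\omega$ be the
point with itinerary $(\omega_i)_{i\ge0}$. Cylinders shrink exponentially,
so Condition D holds. If $\mu$ is absolutely continuous, then so do M.1
and M.2. In particular, Corollary~\ref{cor:gaps} applies to the Gauss map,
with $R=1$.

\end{document}
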